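# Critical slowing down of the Glauber dynamics at a first-order reconstruction threshold on regular trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics for the $q$-state Potts model on the complete $b$-ary tree with $n$ vertices, near the reconstruction threshold. For $q\ge5$ this threshold is of first order: the information that the leaves carry about the root appears with a jump. We prove that the exponent of the mixing time is nevertheless continuous, with a square-root singularity. For all $q\ge5$ and $b\ge2$, the mixing time is $n^{1+o(1)}$ at the threshold and $n^{1+\Theta(\sqrt\delta)}$ at distance $\delta$ beyond it. For large $q$ and $b$ we prove a power law, as predicted by the mean-field theory of glasses: the relaxation time is $n(\ln n)^{\Theta(1)}$ at the threshold and $n\delta^{-\Theta(1)}$ at distance $\delta$ before it.

## 1. Introduction

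Local Markov chains on trees and tree-like graphs are expected to slow down at the reconstruction threshold, where a typical boundary condition begins to influence the root. Much is now known about where the slowdown occurs. This paper concerns how it occurs when the threshold is of first order. That is the case physicists identify with the dynamical glass transition [11].

Let $T_h$ be the complete tree with branching factor $b\ge2$, height $h$, root $r$ and $n$ vertices. For $-1/(q-1)<\theta<1$, put
$$M_{st}=\theta\,\mathbf 1\{s=t\}+(1-\theta)/q,\qquad s,t\in\{1,\dots,q\}.$$
The Potts measure is $\mu(\sigma)\propto\prod_{uv}M_{\sigma(u)\sigma(v)}$, the product being over edges. It is ferromagnetic for $\theta>0$ and antiferromagnetic for $\theta<0$. The endpoint $\theta=-1/(q-1)$ gives proper colorings. One step of the Glauber dynamics resamples the color of a uniformly chosen vertex given all other colors. We write $T_{\rm relax}$ for the inverse spectral gap, and $T_{\rm mix}$ for the worst-case time to reach variation distance $1/(2\mathrm e)$.

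The influence of level $j$ on the root is measured by
$$x_j=\mathrm E\sum_s\big(\Pr[\sigma(r)=s\mid\text{colors at depth }j]-1/q\big)^2 .$$
Reconstruction holds if $\lim_j x_j>0$. For each sign of $\theta$ this property is monotone in $|\theta|$, and it holds when $b\theta^2>1$ (the Kesten–Stigum bound). Throughout, $\theta_c$ is either the ferromagnetic threshold, or the antiferromagnetic one provided it exceeds $-1/(q-1)$. Sly [14, Theorem 1.2] proved that $b\theta_c^2<1$ for all $q\ge5$ and $b\geq 2$. As we recall in Section 3, this forces $\lim_jx_j$ to jump at $\theta_c$.

Berger, Kenyon, Mossel and Peres [1] showed that $T_{\rm relax}$ is always polynomial in $n$, and that it is superlinear when reconstruction holds. Rapid mixing in the nonreconstruction regime was established by Martinelli, Sinclair and Weitz [9, 10] and by Sly and Zhang [15]. Tetali, Vera, Vigoda and Yang [16] determined the exponent for colorings with $Cb/\ln b$ colors. It is $\max(1,1/C)+o_b(1)$, which exhibits the transition to first order in $b$. On sparse random graphs, Galanis and Zhang [5] recently gave a sampler for colorings that reaches the same scale.

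The critical behavior has been analyzed at continuous transitions. Ding, Lubetzky and Peres [4] treated the Ising model, addressing a problem from [1]. There $T_{\rm relax}/n$ is polynomial in $h$ at criticality, and the exponent grows linearly beyond it. A power law for a kinetically constrained model with a continuous transition is proved in [2].

At a first-order threshold we know of no earlier upper bound better than $n^{1+O(1)}$. As such a threshold is approached, the block arguments of [9, 10] give a bound exponential in the correlation length. Mode-coupling theory [6] predicts a power law instead. Montanari and Semerjian [12] observed one numerically for a diluted spin glass, and proved general inequalities between length and time scales that leave the question open.

Our first result determines the singularity of the exponent. In all statements $\theta$ has the sign of $\theta_c$, and $h\ge2$.

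**Theorem 1.** *For all $q\ge5$ and $b\ge2$ there are $c,C,\delta_0>0$ such that, for $|\theta|=|\theta_c|+\delta$ with $0\le\delta\le\delta_0$,*
$$c\,n\,\mathrm e^{c\sqrt\delta\,h}\ \le\ T_{\rm relax},\,T_{\rm mix}\ \le\ n\,\mathrm e^{C\sqrt\delta\,h+C\sqrt h}.$$

Thus both times are $n^{1+o(1)}$ at $\theta_c$, although the root is reconstructible there. Our second result is the power law.

**Theorem 2.** *There is $q_0$ such that, for all $q\ge q_0$ and $b\ge b_0(q)$, there are $c,C,\delta_0>0$ for which the following hold when $0\le\delta\le\delta_0$.*

1. *For $|\theta|=|\theta_c|-\delta$,*
$$c\,n\min(h,1/\delta)\le T_{\rm relax}\le n\min(h,1/\delta)^C .$$
2. *For $|\theta|=|\theta_c|+\delta$,*
$$T_{\rm relax},\,T_{\rm mix}\le n\,h^C\mathrm e^{C\sqrt\delta\,h}.$$

**Remark.** The upper bound in Theorem 1 holds for every $q\ge2$. The lower bounds in both theorems hold whenever reconstruction holds at $\theta_c$.

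The same method improves the general bound in terms of the correlation length $\ell$, from $\mathrm e^{O(\ell)}$ to $\mathrm e^{O(\sqrt\ell)}$.

**Theorem 3.** *Let $q,b\ge2$, and let $\Theta\subset(-1/(q-1),1)\setminus\{0\}$ be compact. There are $c_0,C>0$ with the following property. If $\theta\in\Theta$ has nonreconstruction and $\ell\ge1$ satisfies $\ell x_\ell\le c_0$, then $T_{\rm relax}\le n\,\mathrm e^{C\sqrt\ell}$ for every $h$.*

## 2. Proof overview

### 2.1. Upper bounds

Block dynamics pays for the worst boundary condition of each block. We instead reveal a random set of colors and bound the relaxation of the root on average over what is revealed.

The main estimate is a recursion for an $H_{-1}$ norm, in the spirit of the resolvent method [7]. Its linear part is exactly the linearization of the static recursion for reconstruction. Its error is quadratic in the autocorrelation function, like the memory term of mode-coupling theory.

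We apply the recursion simultaneously to a nested family of observations, running from everything to nothing. Each loss of $\epsilon$ in information costs a constant factor in time. Each level of the tree costs a factor $\mathrm e^{O(\epsilon+\delta/\epsilon)}$. This gives
$$\ln(T_{\rm relax}/n)\lesssim 1/\epsilon+(\epsilon+\delta/\epsilon)h,$$
and optimizing $\epsilon$ gives the upper bound in Theorem 1. For Theorem 2 we show that the static recursion has a nondegenerate tangency at $\theta_c$, and we let $\epsilon$ grow with the distance from it.

### 2.2. Lower bounds

As in [13, 16], the test function comes from a reconstruction algorithm. Beyond the threshold we can delete a fraction $\eta\asymp\delta$ of the edges and still reconstruct. We average the resulting posterior over the deletions.

We show that this averaging reduces the total influence by a constant factor every $O(\eta^{-1/2})$ levels. If it did not, the fluctuations caused by the deletions would make the total influence before averaging too large for a stable fixed point.

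## 3. Technical preliminaries

Constants $c,C>0$, including those implicit in $\asymp$, depend only on $b$, $q$ and a compact set $\Theta$ as in Theorem 3. For Theorems 1 and 2, $\Theta$ is a neighborhood of $\theta_c$. Products and quotients of vectors are entrywise, and $u\cdot v$ is the inner product.

Let $\mathcal E(f)=\sum_v\mathrm E\,\mathrm{Var}_v(f)$, where $\mathrm{Var}_v$ is the variance given all colors except that of $v$. Then $T_{\rm relax}=n\sup_f\mathrm{Var}(f)/\mathcal E(f)$. Let $t_h$ be this supremum when the root is attached to an external vertex of fixed color. The attachment changes $\mu$ by a bounded density, and
$$T_{\rm relax}\asymp n\,t_h,\qquad c\,T_{\rm relax}\le T_{\rm mix}\le Cnh\sum_{j\le h}t_j. \tag{1}$$
The last inequality follows as in [9, Theorem 5.7] and [16, Section 8]. We have $\mathrm{Ent}(f^2)\le \mathrm E\,\mathrm{Ent}(f^2\mid\sigma(r))+C\,\mathrm{Var}(f)$, and the first term tensorizes over the subtrees. So the inverse log-Sobolev constant of $\mathcal E$ is at most $C\sum_jt_j$. Passing to $T_{\rm mix}$ costs a factor $O(n\ln\ln(1/\min\mu))=O(nh)$; see [3].

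### 3.1. Channels

Suppose a vertex has a uniform color and we make an observation $\xi$ in its subtree. Its *message* $m$ is $q$ times the posterior law of its color. Put $L=Mm$. Then $L_s\in[c,C]$ is the density of $\xi$ given that the parent has color $s$, relative to the unconditional law of $\xi$.

A *channel* $W$ is a permutation-invariant law of a vector $m\ge0$ with $\sum_sm_s=q$. Put $x(W)=q^{-2}\mathrm E|m-\mathbf1|^2$. Write $W\preceq W'$ if there is a coupling with $\mathrm E[m'\mid m]=m$, that is, if the first observation can be simulated from the second. We take such couplings to be permutation invariant. They satisfy
$$x(W')-x(W)=q^{-2}\mathrm E|m'-m|^2 .$$

Observing each of the $b$ children through $W$ gives the channel $\mathcal TW=\mathcal T_\theta W$. Explicitly, take $B=L_1\cdots L_b$ with independent factors, and let $\langle B\rangle=q^{-1}\sum_sB_s$. Then $\mathcal TW$ is the law of $B/\langle B\rangle$ after reweighting by $\langle B\rangle$. If $W_{\rm id}$ reveals the color, then $x_j=x(\mathcal T^jW_{\rm id})$.

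For $0<\alpha\le1$, let $W^\alpha$ be the law of $\alpha m+(1-\alpha)\mathbf1$. Then
$$W^\alpha\preceq W,\qquad x(W^\alpha)=\alpha^2x(W),\qquad \mathcal T_{\alpha\theta}W=\mathcal T_\theta W^\alpha. \tag{2}$$

A *form* is a function $F(\nu,\psi)$ that is quadratic in $\psi\in\mathbb R^q$. Here $\nu$ ranges over positive vectors whose entries have ratios at most $(\max M/\min M)^b$. Inequalities between forms are pointwise. Define
$$\mathcal I_W(\nu,\psi)=\mathrm E\frac{(\psi\cdot L)^2}{\nu\cdot L},\qquad \mathcal U(\nu,\psi)=\sum_s\frac{\psi_s^2}{\nu_s}-\frac{(\psi\cdot\mathbf1)^2}{\nu\cdot\mathbf1},$$
and the order-preserving linear operator
$$(\mathcal K_WF)(\nu,\psi)=b\,\mathrm E\,F\big((M\nu)A,(M\psi)A\big),\qquad A=L_1\cdots L_{b-1},$$
where the $L_i$ are independent and drawn from $W$. Note that $(M\nu)A$ is again in the allowed range.

Comparing the forms $\mathcal I_W$ is a version of the $\chi^2$ description of the less-noisy order [8], and Lemma 5(i) below is its standard tensorization. Color symmetry gives the following stronger comparison.

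**Lemma 4.** *If $W\preceq W'$, then $\mathcal I_{W'}-\mathcal I_W\asymp(x(W')-x(W))\,\mathcal U$.*

*Proof.* Normalize $\nu\cdot\mathbf1=1$ and put $\varphi=\psi/\nu$. Then $\mathcal U=\mathrm{Var}_\nu\varphi\asymp(\operatorname{osc}\varphi)^2$. With $p\propto\nu L$, the martingale property gives
$$\mathcal I_{W'}-\mathcal I_W=\mathrm E\Big[(\nu\cdot L')\Big(\frac{\psi\cdot L'}{\nu\cdot L'}-\frac{\psi\cdot L}{\nu\cdot L}\Big)^2\Big]\asymp\mathrm E\,\mathrm{Cov}_p(\varphi,L'/L)^2 .$$
The covariance is at most $\operatorname{osc}\varphi\cdot\operatorname{osc}(L'/L)$ in absolute value. It is at least a constant multiple of this product when $\varphi$ and $L'/L$ are similarly ordered, since then all terms in
$$\mathrm{Cov}_p(\varphi,\varphi')=\sum_{s<t}p_sp_t(\varphi_s-\varphi_t)(\varphi'_s-\varphi'_t)$$
are nonnegative. A uniform permutation of $(L,L')$ achieves this ordering with probability at least $1/q!$. Finally, $\operatorname{osc}(L'/L)\asymp|L'-L|=|\theta|\,|m'-m|$. ∎

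**Lemma 5.** *Put $\mathcal D=\mathcal I_{W'}-\mathcal I_W$ and $\Delta=x(W')-x(W)$.*

(i) *If $\mathcal D\ge0$, then $\mathcal I_{\mathcal TW}\le\mathcal I_{\mathcal TW'}$.*

(ii) *If $W\preceq W'$, then $\mathcal TW\preceq\mathcal TW'$ and $x(\mathcal TW')-x(\mathcal TW)\asymp\Delta$. Moreover, for $\mathcal K\in\{\mathcal K_W,\mathcal K_{W'}\}$,*
$$|\mathcal I_{\mathcal TW'}-\mathcal I_{\mathcal TW}-\mathcal K\mathcal D|\le C\Delta^2\,\mathcal U .$$

*Proof.* Let $G_k$ be the expectation of
$$\frac{((M\psi)\cdot L_1\cdots L_b)^2}{(M\nu)\cdot L_1\cdots L_b}$$
when $k$ of the independent factors come from $W'$ and the rest from $W$. Then
$$G_0=\mathcal I_{\mathcal TW},\quad G_b=\mathcal I_{\mathcal TW'},\quad b(G_1-G_0)=\mathcal K_W\mathcal D,\quad b(G_b-G_{b-1})=\mathcal K_{W'}\mathcal D. \tag{3}$$
Each $G_{k+1}-G_k$ is an average of values $\mathcal D((M\nu)A,(M\psi)A)$, which proves (i).

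If $W\preceq W'$, simulating the observations child by child gives $\mathcal TW\preceq\mathcal TW'$. Since $M$ is invertible, $\mathcal U((M\nu)A,(M\psi)A)\asymp\mathcal U(\nu,\psi)$. So Lemma 4, applied to both pairs of channels, gives the claim about $x$.

For the last claim it suffices by (3) to bound the second differences of $G_k$. They are unchanged when a multiple of $\nu$ is added to $\psi$. So assume $\nu\cdot\mathbf1=1$ and $\psi\cdot\mathbf1=0$, which makes $\mathcal U\asymp|\psi|^2$. A second difference is the expectation of a mixed difference in two arguments. Expand to second order in each. The first-order terms vanish by the martingale property, and the remainder is $O(|\psi|^2(\mathrm E|L'-L|^2)^2)$. ∎

For $\psi\cdot\mathbf1=0$, symmetry gives $\mathcal I_W(\mathbf1,\psi)=\frac{q}{q-1}\theta^2|\psi|^2x(W)$. Taking the smaller channel in Lemma 5 to be trivial, we recover the known estimate (see [14])
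$$x(\mathcal TW)\le b\theta^2x(W)+Cx(W)^2. \tag{4}$$
Each $x_j$ is continuous in $\theta$, so by (4) nonreconstruction is an open condition where $b\theta^2<1$. Hence for $q\ge5$ reconstruction holds at $\theta_c$. We write $W_*=\lim_j\mathcal T_{\theta_c}^jW_{\rm id}$ for the resulting fixed point, which has $x(W_*)>0$.

### 3.2. The level of a channel

Fix a *reference parameter* $\theta'=\alpha\theta\in\Theta$ with $0<\alpha\le1$ that has nonreconstruction. For $0\le y\le1$, let $O_y$ be the mixture $(1-y)W_{\rm id}+y\,\mathcal T_{\theta'}W_{\rm id}$, and set $O_{y+1}=\mathcal T_{\theta'}O_y$ for $y\ge0$. By Lemma 5, these channels decrease in $y$, and $x(O_y)$ decreases strictly and continuously from $x_0$ to $0$.

Reindex them as $Q_a$, $0\le a\le x_0$, so that $x(Q_a)=a$ and $Q_0$ is trivial. Then
$$\mathcal T_{\theta'}Q_a=Q_{\Phi(a)},\qquad V(a):=a-\Phi(a)\ge0,$$
where $\Phi$ is increasing and Lipschitz. Define the *level* of a channel by
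$$H(W)=\min\{a:\mathcal I_W\le\mathcal I_{Q_a}\},$$
the forms being those of the parameter $\theta$. Thus $H(Q_a)=a$.

**Lemma 6.** (i) *If $W\preceq W'$, then $H(W')-H(W)\asymp x(W')-x(W)$.*

(ii) *For every $W$, $H(\mathcal T_\theta W)\le\Phi(H(W))+C(1-\alpha)$.*

*Proof.* By Lemma 4, changing $a$ by $\Delta$ changes $\mathcal I_{Q_a}$ by a form comparable to $\Delta\,\mathcal U$. Passing from $W$ to $W'$ does the same, with $\Delta=x(W')-x(W)$. So $\mathcal I_W\le\mathcal I_{Q_a}$ implies $H(W')\le a+C\Delta$. Conversely, suppose $\mathcal I_{W'}\le\mathcal I_{Q_a}$. Comparison with $Q_0$ gives $a\ge c\Delta$, and then $H(W)\le a-c\Delta$ for a small enough $c$. This proves (i).

For (ii), let $a=H(W)$. Lemma 5(i) gives $H(\mathcal T_\theta W)\le H(\mathcal T_\theta Q_a)$. By (2), Lemma 5(ii) and part (i), this exceeds $H(\mathcal T_\theta Q_a^\alpha)=\Phi(a)$ by at most $C(1-\alpha)$. ∎

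## 4. Upper bound on the relaxation time: Proofs for Theorems 1 and 3

Attach an external vertex to the root of $T_h$, and give the vertices of $T_h$ independent uniform labels $U_v\in[0,1]$. For $0\le y\le h+1$, reveal the color of $v$ if $\operatorname{height}(v)+U_v\le y$, where leaves have height $0$. The observation $\xi$ consists of all labels and all revealed colors. Expectations over $\xi$ are taken with a uniform external color.

Let $W_{h,y}$ be the channel of $\xi$. It increases with $y$ from the trivial channel to $W_{\rm id}$, and $x(W_{h,y})$ is continuous in $y$. For $h\geq 1$ and $y\le h$ we have $W_{h,y}=\mathcal TW_{h-1,y}$.

Let $\mu^{t,\xi}$ be the law of the hidden colors, given $\xi$ and the external color $t$. Let $\mathcal E^{t,\xi}$ be its Dirichlet form, and let $P_u$ be the semigroup that updates each hidden vertex at rate one. For mean-zero $g\in L^2(\mu^{t,\xi})$, put
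$$\|g\|_{-1}^2=\sup_f\frac{\langle g,f\rangle^2}{\mathcal E^{t,\xi}(f)}=\int_0^\infty\langle g,P_ug\rangle\,du .$$
We use this for $g^{s,t,\xi}=d\mu^{s,\xi}/d\mu^{t,\xi}-1$, which is a bounded function of the root color. Define
$$\Gamma^\xi(u)=\sum_{s,t}\langle g^{s,t,\xi},P_ug^{s,t,\xi}\rangle,\qquad\Gamma_{h,y}=\mathrm E\,\Gamma^\xi,\qquad\tau_{h,y}=\int_0^\infty\Gamma_{h,y}(u)\,du .$$

Our main estimate is the following.

**Proposition 7.** *Let $\epsilon:[0,x_0]\to[\epsilon_0,1]$ be $1$-Lipschitz, with $\epsilon_0>0$, and let $0<\gamma\le1/2$. Suppose that every channel $W$, with $a=H(W)$, satisfies*
$$H(\mathcal TW)\le a-\epsilon(a)^2+\gamma\,\epsilon(a). \tag{5}$$
*Then, for all $h\geq 0$ and $y$,*
$$\tau_{h,y}\le C\epsilon_0^{-2}\exp\Big(C\gamma h+C\int_0^{x_0}\frac{da}{\epsilon(a)}\Big).$$

**Lemma 8.** *We have $t_h\le C\sum_{j\le h}\tau_{j,0}$. There is $c_0>0$ such that, if $\ell\geq 1$ and $\ell x_\ell\le c_0$, then $t_h\le C\ell\,\tau_{\ell,1}$ for every $h$.*

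*Proof of the upper bound in Theorem 1, and of Theorem 3.* For Theorem 1 we may assume that $h$ is large. Take $|\theta'|=|\theta_c|-h^{-2}$ and the constant function $\epsilon=\sqrt\delta+h^{-1/2}$. By Lemma 6(ii), condition (5) holds with $\gamma=C\epsilon\le1/2$. Proposition 7, Lemma 8 and (1) give the bound.

For Theorem 3, take $\theta'=\theta$ and $\epsilon=\gamma=1/(2\sqrt\ell)$, and use the second part of Lemma 8. ∎

### 4.1. A recursion over one level

For $\zeta\in\mathbb R^q$ with zero sum, put
$$R^{t,\xi}(\zeta)=\Big\|\sum_s\zeta_sg^{s,t,\xi}\Big\|_{-1}^2=\sup_f\frac{\big(\sum_s\zeta_s\mu^{s,\xi}(f)\big)^2}{\mathcal E^{t,\xi}(f)} .$$
Let $\dot p(\nu,\psi)$ be the derivative at $z=0$ of the probability vector proportional to $\nu+z\psi$. Define the form
$$\mathcal V_{h,y}(\nu,\psi)=\mathrm E\sum_t\nu_tL_t\,R^{t,\xi}\big(\dot p(\nu L,\psi L)\big).$$
For a basis vector $\mathbf e_s$ we have $\dot p(L,\mathbf e_sL)=p_s(\mathbf e_s-p)$, where $p=L/q$. Every $\mathbf e_s-\mathbf e_t$ is a bounded combination of these vectors. Therefore
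$$\mathcal V_{h,y}\le S\,\mathcal U\quad\Longrightarrow\quad\tau_{h,y}\le CS. \tag{6}$$

**Lemma 9.** *For $h\ge1$ and $y\le h$,*
$$\mathcal V_{h,y}\le\mathcal K_{W_{h-1,y}}\mathcal V_{h-1,y}+C\Big(1+\int_0^\infty\Gamma_{h-1,y}(u)^2du\Big)\,\mathcal U .$$

*Proof.* The root is hidden. Fix the observations $\xi_1,\dots,\xi_b$ in the subtrees and the external color $k$. Let $p$ be the law of $\sigma(r)$ under $\mu^{k,\xi}$, and put
$$\zeta'=\sum_s\zeta_s\,\mu^{s,\xi}(\sigma(r)=\cdot\,),\qquad\pi^t=\bigotimes_i\mu^{t,\xi_i}.$$
Write $f_t$ for $f$ with the root color set to $t$. Then
$$\sum_s\zeta_s\mu^{s,\xi}(f)=\sum_{s,t}\zeta'_sp_t\,\pi^s(f_s-f_t)+\sum_tp_t\sum_s\zeta'_s\,\pi^s(f_t).$$
The measures $\pi^s$ have bounded densities with respect to one another. So the first sum is at most $C|\zeta|\,\mu^{k,\xi}(\mathrm{Var}_rf)^{1/2}$ in absolute value.

In the second sum, the density of $\sum_s\zeta'_s\pi^s$ with respect to $\pi^t$ is
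$$\sum_{\emptyset\ne J\subseteq\{1,\dots,b\}}\ \sum_s\zeta'_s\prod_{i\in J}g^{s,t,\xi_i}.$$
The semigroup of $\pi^t$ is a tensor product, so different sets $J$ are orthogonal for $\|\cdot\|_{-1}$. The set $\{i\}$ contributes exactly $R^{t,\xi_i}(\zeta')$. A set containing two indices $i\ne j$ contributes at most $C|\zeta|^2\int\Gamma^{\xi_i}\Gamma^{\xi_j}$.

Now $\mathcal E^{k,\xi}(f)$ is the root term plus the $p$-average of the Dirichlet forms of the $f_t$ under $\pi^t$. By Cauchy–Schwarz,
$$R^{k,\xi}(\zeta)\le\sum_{i,t}p_tR^{t,\xi_i}(\zeta')+C|\zeta|^2\Big(1+\sum_{i<j}\int_0^\infty\Gamma^{\xi_i}\Gamma^{\xi_j}\,du\Big). \tag{7}$$

It remains to average. Put $B=L_1\cdots L_b$. The $\xi_i$ have joint density $\langle B\rangle$ relative to independent copies, and $L=MB/\langle B\rangle$. So in $\mathcal V_{h,y}$ we may take the $\xi_i$ independent and replace $L$ by $MB$. Since $p_t=M_{kt}B_t/(MB)_k$, the choice $\zeta=\dot p(\nu L,\psi L)$ gives
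$$\sum_k\nu_k(MB)_k\,p_t=(M\nu)_tB_t,\qquad\zeta'=\dot p\big((M\nu)B,(M\psi)B\big).$$
Hence the first term of (7) averages to exactly $\mathcal K_{W_{h-1,y}}\mathcal V_{h-1,y}$. For the second term, use independence and $(\nu\cdot\mathbf1)|\zeta|^2\le C\,\mathcal U(\nu,\psi)$. ∎

We control the quadratic term by revealing more vertices.

**Lemma 10.** *Let $y\le y'$ and $\Delta=x(W_{h,y'})-x(W_{h,y})$, and let $\xi$ be the observation at $y$. Then $g^{s,t,\xi}=g_1+g_2$, where*
$$\mathrm E\|g_2\|_2^2\le C\Delta,\qquad\langle g_1,f\rangle^2\le X(\xi)\sum_{v\text{ hidden at }y'}\mu^{t,\xi}(\mathrm{Var}_vf),\qquad\mathrm EX\le C\tau_{h,y'} .$$
*Consequently, $\Gamma_{h,y}(u)\le C\Delta+C\tau_{h,y'}/u$.*

*Proof.* Let $\xi'$ be the observation at $y'$, with vector $L'$. Let $g_2$ be the conditional expectation of $g^{s,t,\xi}$ given $\xi'$. Then $1+g_2=L'_sL_t/(L_sL'_t)$, so $|g_2|\le C|L'-L|$. Also $g_1=(1+g_2)\,g^{s,t,\xi'}$.

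Condition on $\xi'$ and apply Cauchy–Schwarz. This gives the second inequality, with $X$ a constant times the $\mu^{t,\xi}$-average of $\|g^{s,t,\xi'}\|_{-1}^2$. Conditioning on the external color changes the law of $\xi'$ given $\xi$ by the bounded density $L'_t/L_t$, which gives both bounds on expectations. Finally, the spectral theorem gives $\langle g_1,P_ug_1\rangle\le\|g_1\|_{-1}^2/u$. ∎

### 4.2. Induction over all scales: Proof of Proposition 7

Write $\mathcal I_{h,y}$ and $H_{h,y}$ for the form and the level of $W_{h,y}$. If $H_{h,y}=a$, choose $y^+\ge y$ with $H_{h,y^+}=\min(a+\epsilon(a),x_0)$, and put $\mathcal D_{h,y}=\mathcal I_{h,y^+}-\mathcal I_{h,y}$. By Lemmas 4 and 6,
$$\mathcal D_{h,y}\asymp\min(\epsilon(a),x_0-a)\,\mathcal U. \tag{8}$$
For constants $C_1\ge1$ and $\kappa\ge3$, we prove by induction on $h$ that, for all $y$,
$$\mathcal V_{h,y}\le S_h(H_{h,y})\,\mathcal D_{h,y},\qquad S_h(a):=\frac{C_1}{\epsilon_0^2}\exp\Big(5\kappa\gamma h+\kappa\int_a^{x_0}\frac{dz}{\epsilon(z)}\Big). \tag{9}$$
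By (6) and (8), this proves the proposition. The constants $C$ below do not depend on $C_1$ or $\kappa$.

Suppose first that $y\ge h$, which covers the case $h=0$. Only the root can be hidden, and it is hidden with probability $h+1-y\asymp x_0-H_{h,y}$. Thus $\mathcal V_{h,y}\le C(x_0-H_{h,y})\,\mathcal U$, and (9) holds for large $C_1$.

Now let $y<h$. Put
$$a=H_{h-1,y},\quad a'=H_{h,y},\quad\epsilon=\epsilon(a),\quad\epsilon'=\epsilon(a'),\quad S=S_{h-1}(a).$$

*The quadratic term.* Let $a_0=a$ and $a_{k+1}=\min(a_k+\epsilon(a_k),x_0)$. Choose $y_k\geq y$ with $H_{h-1,y_k}=a_k$. By the Lipschitz property, $\epsilon(a_k)$ and $a_k-a$ are at most $2^k\epsilon$, and $S_{h-1}(a_k)\le2^{-\kappa k}S$ whenever $a_k<x_0$. If $a_k=x_0$, the root is revealed and $\tau_{h-1,y_k}=0$. So in all cases the induction hypothesis gives
$$\tau_{h-1,y_k}\le C\,2^k\epsilon\,2^{-\kappa k}S .$$
By Lemma 10, $\Gamma_{h-1,y}(u)\le C\epsilon S/u$ for $u\ge S$. For $k\geq 1$ and $2^{-\kappa k}S\le u\le2^{-\kappa(k-1)}S$, the same lemma gives $\Gamma_{h-1,y}(u)\le C2^k\epsilon$. Since $\kappa\ge3$ and $\epsilon^2S\ge1$,
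$$1+\int_0^\infty\Gamma_{h-1,y}(u)^2du\le C\epsilon^2S .$$

*The linear term.* Let $y^+$ be the parameter chosen for $(h-1,y)$. Lemma 9, the induction hypothesis and Lemma 5(ii) give
$$\mathcal V_{h,y}\le S\big(\mathcal I_{h,y^+}-\mathcal I_{h,y}+C\epsilon^2\,\mathcal U\big).$$
Condition (5) at $y$ gives $\epsilon^2\le a-a'+\gamma\epsilon$. At $y^+$ it gives
$$H_{h,y^+}\le a+\epsilon+2\gamma\epsilon\le a'+\epsilon'+2|a-a'|+2\gamma\epsilon .$$
By Lemmas 4 and 6, it follows that
$$\mathcal V_{h,y}\le S\big(\mathcal D_{h,y}+C(|a-a'|+\gamma\epsilon)\,\mathcal U\big).$$
The root is hidden, so $a'\le x_0-c$, and (8) gives $\mathcal U\le C\mathcal D_{h,y}/\epsilon'$. Using $\epsilon\le\epsilon'+|a-a'|$, we obtain a constant $C_2$ with
$$\mathcal V_{h,y}\le S\,(1+C_2\gamma)\big(1+C_2|a-a'|/\epsilon'\big)\mathcal D_{h,y}.$$

Take $\kappa=\max(3,C_2)$ and let $J=\int_{a'}^a dz/\epsilon(z)$. The Lipschitz property gives $|J|\ge\ln(1+|a-a'|/\epsilon')$. If $a'>a$, then $a'-a\le\gamma\epsilon$ by (5), so $|J|\le2\gamma$. In either case $|J|\le J+4\gamma$. Therefore
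$$\mathcal V_{h,y}\le S\,\mathrm e^{\kappa\gamma+\kappa|J|}\,\mathcal D_{h,y}\le S\,\mathrm e^{5\kappa\gamma+\kappa J}\,\mathcal D_{h,y}=S_h(a')\,\mathcal D_{h,y}.$$
This completes the induction. ∎

### 4.3. From the root to the spectral gap: Proof of Lemma 8

Let $\mu^t$ be the measure with external color $t$ and nothing revealed. Since $M$ is invertible,
$$\mathrm{Var}_{\mu^t}\big(\mathrm E[f\mid\sigma(r)]\big)\le C\sum_s\big(\mu^s(f)-\mu^t(f)\big)^2. \tag{10}$$
The right side is at most $C\tau_{h,0}\,\mathcal E(f)$. The variance given $\sigma(r)$ tensorizes over the subtrees. So $t_h\le t_{h-1}+C\tau_{h,0}$, which proves the first claim.

The second claim is an averaged version of the block argument in [9]. Regard $f$ as a function on $T_{h+\ell}$; this does not increase $\mathcal E(f)$. Expose the colors in breadth-first order, and let $D_w$ be the martingale increment of $f$ at $w$. For $w\in T_h$, let $B_w$ consist of $w$ and its descendants within distance $\ell$. Let $f_w$ be the conditional expectation of $f$ given the colors before $w$ and those in $B_w$.

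Expose $B_w$ in the same order. By the Markov property, the increment of $f_w$ at $u$ is a conditional expectation of $D_u$. So the mean variance of $f_w$, given the colors before $w$, is at most $\sum_{u\in B_w}\|D_u\|_2^2$. If $u$ is not a leaf of $B_w$, then $f_w$ conditions on all neighbors of $u$, so $\mathrm E\,\mathrm{Var}_uf_w\le\mathrm E\,\mathrm{Var}_uf$.

Apply (10) to $f_w$ on $B_w$, followed by Lemma 10 with $y=0$ and $y'=1$. We get
$$\|D_w\|_2^2\le Cx_\ell\sum_{u\in B_w}\|D_u\|_2^2+C\tau_{\ell,1}\sum_{u\in B_w}\mathrm E\,\mathrm{Var}_uf .$$
Each vertex lies in at most $\ell+1$ blocks. Summing over $w$ gives $\mathrm{Var}f\le C\ell x_\ell\mathrm{Var}f+C\ell\,\tau_{\ell,1}\mathcal E(f)$, which proves the claim for small $c_0$. ∎

## 5. A power law for many colors: Proof of the upper bounds in Theorem 2

The additional input is that the drift $V$ of Section 3.2 vanishes at most quadratically.

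**Lemma 11.** *Let $q\ge q_0$ and $b\ge b_0(q)$. For every reference parameter $\theta'$ near $\theta_c$, there is a set $F$ of at most $C$ points such that $V(a)\ge c\operatorname{dist}(a,F)^2$ for all $a$.*

*Proof of the upper bounds in Theorem 2.* We may assume that $h$ is large. If $|\theta|=|\theta_c|+\delta$, take $|\theta'|=|\theta_c|-h^{-2}$ and $\epsilon_0=1/h+\sqrt\delta$. If $|\theta|<|\theta_c|$, take $\theta'=\theta$ and $\epsilon_0=1/h$. Put
$$\epsilon(a)=\max\big(c'\operatorname{dist}(a,F),\,\epsilon_0\big)$$
for a small constant $c'$. Then $\epsilon^2\le V+\epsilon_0\epsilon$ and $\int da/\epsilon(a)\le C\ln h$. By Lemma 6(ii), condition (5) holds with $\gamma=C\epsilon_0$. Proposition 7, Lemma 8 and (1) now give part 2, and the bound $nh^C$ in part 1.

Let $|\theta|=|\theta_c|-\delta$ with $\delta>0$. Take $|\theta''|=|\theta_c|-\delta/2$, and let $H$ be the level for $\theta''$ with itself as reference. Lemma 6(i) gives $H\asymp x$. With $\alpha=\theta/\theta''$, (2) and Lemma 6 give
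$$H(\mathcal T_\theta W)\le H(W^\alpha)\le(1-c\delta)H(W).$$
So $x_j\le C\mathrm e^{-c\delta j}$, and $\ell=\lceil\delta^{-2}\rceil$ satisfies $\ell x_\ell\le c_0$. The first paragraph, applied at height $\ell$, gives $\tau_{\ell,1}\le\ell^C$. Lemma 8 then gives the bound $n\delta^{-C}$. ∎

### 5.1. The Gaussian limit

As in Sly [14], the recursion has a Gaussian limit for large $b$. Let $Z_1,\dots,Z_q$ be independent standard normals, and let $p$ be the probability vector with $p_s\propto\exp(z\mathbf1\{s=1\}+\sqrt zZ_s)$. This is the posterior of a uniform color observed in Gaussian noise, given that the color is $1$. Put
$$g(z)=\mathrm E|p|^2-1/q=\mathrm Ep_1-1/q .$$

**Lemma 12.** *As $q\to\infty$, the minimum $\omega_*=\min_{z>0}z/g(z)$ is at most $(2+o(1))\ln q$. For large $q$, every minimizer has $g''(z)<0$.*

*Proof.* Write $C_p=\operatorname{diag}(p)-pp^{\mathsf T}$. Itô's formula for the posterior martingale gives $g'=\mathrm E\operatorname{tr}C_p^2$. Hence $0<g'\le g+1/q$, and $g(z)\le(\mathrm e^z-1)/q$.

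Put $\beta=\sqrt z$, $\beta_0=\sqrt{2\ln q}$ and $Y=\ln\sum_{s\ge2}\mathrm e^{\beta Z_s}$. Let $Z_0$ be an independent standard logistic variable. Let $\mathsf N$ and $\mathsf n$ be the normal distribution function and density. Integrating over $Z_1$ gives
$$g+1/q=\mathrm E\,\mathsf N(X),\qquad X=\beta-(Y+Z_0)/\beta .$$
Dots denote derivatives in $\beta$. The quantity $Y-\beta\dot Y$ is an entropy, so it lies in $[0,\ln q]$. Also $\ddot Y\ge0$. Thus
$$\dot X=1+(Y-\beta\dot Y+Z_0)/\beta^2,\qquad\ddot X\le-2(\dot X-1)/\beta .$$

Let $\beta\ge\beta_0$, and let $\mathcal G$ be the event that $Y/\beta\le\beta_0+1/2$ and $|Z_0|\le\beta_0/4$. The ratio $Y/\beta$ decreases in $\beta$, and $\mathrm E\,\mathrm e^Y\le\mathrm e^{\beta_0^2}$ at $\beta_0$. So $\Pr[\mathcal G^c]\le3\mathrm e^{-\beta_0/4}$. On $\mathcal G$ we have $X\ge\beta-\beta_0-3/4$ and $\dot X\ge3/4$. Taking $\beta=\beta_0+\sqrt{\beta_0}$ proves the first claim.

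A minimizer therefore has $g\ge(1-o(1))\beta^2/\beta_0^2$, and in particular $\beta\le2\beta_0$. This inequality fails in each of the following ranges. In the last two we use that $Y/\beta\ge\max_{s\ge2}Z_s=\beta_0-o(1)$ in probability.

- For $\beta\le\beta_0/2$, we have $g/\beta^2\le q^{-1/2}$.
- For $\beta_0/2\le\beta\le0.95\beta_0$, we have $g=o(1)$.
- For $0.95\beta_0\le\beta\le\beta_0+1$, we have $g\le\mathsf N(1)+o(1)<0.85$.

Hence $\beta\ge\beta_0+1$ and $g\ge1/2$. The first-order condition gives $\mathrm E[\mathsf n(X)\dot X]=\dot g=2g/\beta\ge1/\beta$. Moreover,
$$4\beta^2g''(z)=\ddot g-\dot g/\beta\le-\mathrm E\Big[\mathsf n(X)\Big(X\dot X^2+\frac{3\dot X-2}\beta\Big)\Big].$$
On $\mathcal G$ the inner bracket is at least $\dot X/(3\beta)$. Since $|\dot X|\le2+|Z_0|$ and $X\mathsf n(X)$ is bounded, the complement contributes $O(\mathrm e^{-\beta_0/8})$. Thus $4\beta^2g''(z)\le-1/(3\beta^2)+O(\mathrm e^{-\beta_0/8})<0$. ∎

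### 5.2. Proof of Lemma 11

Write $\theta$ for the reference parameter and put $\omega=b\theta^2q^2/(q-1)$. Nonreconstruction gives $b\theta^2\le1$. Below, $o_b(1)$ is uniform over channels and over $\nu,\psi$, with $q$ fixed.

Let $\Pi=I-\mathbf1\mathbf1^{\mathsf T}/q$. Let $B(z)$ be the entrywise exponential martingale of a Brownian motion with covariance $\Pi$. Its generator is $\mathcal A=\frac12\sum_{s,t}\Pi_{st}B_sB_t\partial_s\partial_t$.

By symmetry, $L=\mathbf1+\theta(m-\mathbf1)$ has covariance $(\omega x(W)/b)\Pi$. Consider a product of $b$ or $b-2$ independent such vectors whose $x$-values average to $a$. Its second moments are bounded in terms of $q$. By the central limit theorem, it may be replaced by $B(\omega a)$ in the expectation of a continuous function of linear growth, with error $o_b(1)$. In particular,
$$x(\mathcal TW)=g(\omega\,x(W))+o_b(1). \tag{11}$$

Next we estimate the second differences in Lemma 5, for $W\preceq W'$, $\nu\cdot\mathbf1=1$ and $\psi\cdot\mathbf1=0$. Here $M\psi=\theta\psi$, $M\nu=\mathbf1/q+O(\theta)$, and $L'-L$ has covariance $(\omega\Delta/b)\Pi$. Put $\phi(B)=(\psi\cdot B)^2/\langle B\rangle$, so that
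$$\mathrm E\phi(B(z))=\tfrac{q^2}{q-1}|\psi|^2g(z).$$
Let $A$ be the product of the other $b-2$ factors. The derivatives of $\phi(AL_1L_2)$ in $L_1,L_2$ near $\mathbf1$, up to order five, are $O_q(|\psi|^2\langle A\rangle)$. The same holds if we also differentiate in the weights of the denominator. So the Taylor expansion used in Lemma 5 gives
$$\begin{aligned}G_{k+2}-2G_{k+1}+G_k&=\theta^2(\omega\Delta/b)^2\big(\mathrm E\,\mathcal A^2\phi(A)+o_b(1)|\psi|^2\big)\\&=\theta^2(\omega\Delta/b)^2\tfrac{q^2}{q-1}|\psi|^2\big(g''(\omega a)+o_b(1)\big)\end{aligned} \tag{12}$$
for some $a\in[x(W),x(W')]$. Summing these $\binom b2$ terms shows that (4) holds with $C$ depending only on $q$.

By (11), nonreconstruction forces $\omega\le\omega_*+o_b(1)$. Indeed, otherwise $x_j$ never falls below $g(z_*)$, where $z_*$ is a minimizer. So $b\theta^2\le1/2$ for large $q$ and $b$, and $V(a)\ge a/4$ for $a\le a_*(q)$.

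By Lemma 12 the minimizers are finite in number. Surround each by a closed interval on which $g''<0$. Suppose $a\ge a_*$ and $V(a)$ is below a sufficiently small constant depending on $q$. Then (11) shows that $z=\omega a$ nearly minimizes $z/g(z)$, so for large $b$ it lies in one of these intervals.

It remains to treat a corresponding interval $I$ of values of $a$. Take $a-\Delta,a+\Delta\in I$, and put
$$\mathcal K=\mathcal K_{Q_a},\qquad\mathcal D_+=\mathcal I_{Q_{a+\Delta}}-\mathcal I_{Q_a},\qquad\mathcal D_-=\mathcal I_{Q_a}-\mathcal I_{Q_{a-\Delta}} .$$
By (12), the second differences are at most $-c\Delta^2\mathcal U$, where $c$ may now depend on $b$. By Lemma 4, $\mathcal I_{Q_z}-\mathcal I_{\mathcal TQ_z}\asymp V(z)\,\mathcal U$ for every $z$. So (3) yields
$$\mathcal K\mathcal D_+\ge\mathcal D_++\big(c\Delta^2-CV(a+\Delta)\big)\mathcal U,\qquad\mathcal K\mathcal D_-\le\mathcal D_--\big(c\Delta^2-CV(a-\Delta)\big)\mathcal U .$$
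If both coefficients were positive, $\mathcal K^j\mathcal D_+$ would grow exponentially while $\mathcal K^j\mathcal D_-$ stayed bounded. This is impossible, since $\mathcal D_+\asymp\mathcal D_-$.

Hence $\max(V(a_1),V(a_2))\ge c(a_1-a_2)^2$ for all $a_1,a_2\in I$. Let $F$ consist of $0$ and one minimizer of $V$ on each interval $I$. ∎

## 6. Proof of the lower bounds in Theorems 1 and 2

### 6.1. Influence along a path

Extend the coloring to the infinite tree. Close each edge independently with probability $\eta\in[0,1/2]$; we call this the *noise*. Let $W_j$ be the channel that observes the noise and the colors of those vertices at depth $j$ that are joined to the root by open edges. Put $d_j=x(W_j)-x(W_{j+1})$.

A vertex with message $m$ sends $Mm$ to its parent across an open edge, and $\mathbf1$ across a closed one. A *field* at a vertex is the product of the vectors sent by some of its children.

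An *arm* of length $k$ is a downward path $v_0,\dots,v_k$. Let $A_i$ be the field at $v_i$ from the children off the path, viewed as a diagonal matrix. Put
$$K=MA_1M\cdots A_{k-1}M,\qquad K_{st}\propto\lambda_s\rho_t\,\mathrm e^{\Xi_{st}},$$
where $\lambda,\rho$ are probability vectors and $\Xi$ has zero row and column sums. The entries of $\lambda,\rho$ are bounded below. By Birkhoff's contraction theorem for positive matrices, $|\Xi|\le C\mathrm e^{-ck}$. Changing the message at $v_k$ changes the message at $v_0$ by $O(|\Xi|)$.

Cut an arm at an interior vertex with field $A$ into an upper arm 1 and a lower arm 2. With $p\propto\rho_1A\lambda_2$, we have $K_{st}\propto\lambda_1(s)\rho_2(t)\,\mathrm E_p\mathrm e^{\Xi_1(s,\cdot)+\Xi_2(\cdot,t)}$. Therefore
$$\Xi=\Xi_1C_p\Xi_2+O\big(|\Xi_1||\Xi_2|(|\Xi_1|+|\Xi_2|)\big),\quad\lambda=\lambda_1+O(|\Xi_1|),\quad\rho=\rho_2+O(|\Xi_2|), \tag{13}$$
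where again $C_p=\operatorname{diag}(p)-pp^{\mathsf T}$.

We will repeatedly use *approximate independence*. Remove a bounded number of junction vertices, and consider pieces that are subtrees or interiors of arms with their hanging subtrees. Given the junction colors, the pieces are independent, and each conditional law is within constant factors of the marginal law. So the joint law of the pieces is within constant factors of the product of their marginals. Each marginal is invariant under color permutations.

**Lemma 13.** *If the fields of an arm of length $k$ are computed from observations at distance $k+j+1$ below $v_0$, then*
$$\big((1-\eta)b\big)^k\,\mathrm E|\Xi|^2\le C\,d_{j+k}/d_j .$$

*Proof.* Let $\widetilde W_i$ be the mixture of $W_i$ and the trivial channel with weights $1-\eta$ and $\eta$, so that $W_{i+1}=\mathcal T\widetilde W_i$. Put $\mathcal K_i=(1-\eta)\mathcal K_{\widetilde W_i}$ and $\mathcal D_i=\mathcal I_{W_i}-\mathcal I_{W_{i+1}}$. Lemmas 4 and 5 give $d_{i+1}\asymp d_i>0$ and $\mathcal K_i\mathcal D_i\le(1+Cd_i)\mathcal D_{i+1}$. Since $\sum_id_i\le1$,
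$$\mathcal K_{j+k-1}\cdots\mathcal K_j\,\mathcal U\le C(d_{j+k}/d_j)\,\mathcal U .$$
Evaluate at $(\mathbf1,\mathbf e_s)$ and sum over $s$. The left side is $((1-\eta)b)^k$ times the expectation, with independent messages, of
$$\sum_s\mathcal U\big(A_kK^{\mathsf T}\mathbf1,\,A_kK^{\mathsf T}\mathbf e_s\big)\asymp(\mathbf1^{\mathsf T}K\mathbf1)\,|\Xi|^2 .$$
Here $A_k$ is a further product of $b-1$ vectors. The factor $\mathbf1^{\mathsf T}K\mathbf1/q$ is the density of the true law of the messages along the arm, relative to independent ones. ∎

*Proof of the lower bound in Theorem 2.* Take $\eta=0$. For $1\le k\le h$, let $f_k$ be the posterior probability that $\sigma(r)=1$ given level $k$. Then $\mathrm{Var}f_k=x_k/q$. Also $\mathcal E(f_k)\le Cd_{k-1}$, by Lemma 13 with $j=0$ for the arms ending at level $k-1$. So it suffices to find $k\le h$ with $x_k\ge c$ and $d_{k-1}\le C(\delta+1/h)$.

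If $x_h\ge c$, this follows from $\sum_jd_j\le1$. This covers $\delta=0$. For $\delta>0$, apply Lemma 6 at $\theta_c$ with reference parameter $\theta$. Since $W_*$ is a fixed point, $a=H(W_*)$ satisfies $a\ge c$ and $V(a)\le C\delta$.

Choose $j$ with $x_{j+1}<a\le x_j$. Then $x_{j+2}\ge\Phi(\Phi(a))\ge a-C\delta$, so $d_{j+1}\le C\delta$. Either $k=j+2\le h$ works, or $x_h\ge c$. ∎

### 6.2. Averaging over the noise

Now let $|\theta|=|\theta_c|+\delta$ with $\delta>0$, and take $\eta=1-\theta_c/\theta\asymp\delta$. From here on, messages are the almost sure limits as the observed level tends to infinity. A superscript $\circ$ marks a quantity computed without noise. A bar denotes the average over the noise with all colors fixed.

Let $W$ and $W^\circ$ be the laws of the noisy and noiseless messages. Since $W_j^{1-\eta}\preceq\widetilde W_j$, induction and (2) give $W_*\preceq W\preceq W^\circ$. As a function of $\theta$, $x(W^\circ)=\inf_jx_j$ is upper semicontinuous. Hence, as $\delta\to0$,
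$$W^\circ\to W_*,\qquad\mathrm E|m-m^\circ|^2=q^2\big(x(W^\circ)-x(W)\big)\to0. \tag{14}$$

Put $N=\lceil\Lambda\eta^{-1/2}\rceil$, where $\Lambda$ is a constant to be chosen. Below, $o(1)$ refers to $\delta\to0$ with $\Lambda$ fixed, and $c,C$ do not depend on $\Lambda$. For an arm of length $k$, define
$$\chi_k=b^k\,\mathrm E|\Xi|^2,\qquad\bar\chi_k=b^k\,\mathrm E|\bar\Xi|^2 .$$
Since $\sum_jd_j<\infty$, we have $d_{j+k}\le d_j$ for infinitely many $j$. Letting $j\to\infty$ along these indices in Lemma 13 gives, for small $\delta$,
$$\bar\chi_k\le\chi_k\le C\qquad(k\le N). \tag{15}$$

**Lemma 14.** *Put $D=|\lambda-\lambda^\circ|+|\rho-\rho^\circ|+|\Xi|$. Then $b^k\,\mathrm E[|\Xi|^2D^2]=o(1)$, uniformly for $N/10\le k\le N$.*

**Lemma 15.** *For every $\varepsilon>0$ there is $\Lambda$ such that $\bar\chi_N\le\varepsilon$ for all small $\delta$.*

*Proof of the lower bound in Theorem 1.* The case $\delta=0$ is trivial. For $\delta>0$, let $f$ be the conditional expectation of the first coordinate of the noisy root message, given the colors on $T_h$. It depends only on the leaves. Its covariance with $\mathbf1\{\sigma(r)=1\}$ is $x(W)\ge x(W_*)$, so $\mathrm{Var}f\ge c$.

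For a function $\phi$ of a message, put $\|\phi\|=\sup|\nabla\phi|+\sup|\nabla^2\phi|$. An open arm of length $N$ maps the message $m$ at its lower end to $\Psi(m)\propto A_0Km$, where $A_0$ is the field at its upper end. Put $D'=D+|A_0-A_0^\circ|$.

The map $\Psi$ is within $O(D')$ of the constant message proportional to $A_0^\circ\lambda^\circ$. Up to errors $O(|\Xi|D')$, its first two derivatives are linear in $\Xi$ with bounded coefficients that do not depend on the noise. The chain rule gives
$$\big\|\overline{\phi\circ\Psi}\big\|\le C\|\phi\|\,Y,\qquad Y=|\bar\Xi|+\overline{|\Xi|D'} .$$
By (14), (15), Lemma 14 and approximate independence, $b^N\mathrm EY^2\le2\bar\chi_N+o(1)$. For a shorter arm we use the cruder bound with $Y=\overline{|\Xi|}$, together with (15).

Cut the path from the root to a leaf $u$ into $\lfloor h/N\rfloor$ arms of length $N$ and a remainder. Their noises are independent, so we may apply the bound successively from the top, starting with $\phi(m)=m_1$. A closed edge on the path removes all dependence on $u$. Thus the noise-averaged root message, as a function of the message at $u$, has oscillation at most $C\prod_i(CY_i)$.

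Given the color at the top of the $i$th arm, $Y_i$ is independent of the earlier ones and has second moment at most $q\,\mathrm EY_i^2$. By Jensen's inequality, summing over the $b^h$ leaves gives
$$\mathcal E(f)\le C\big(C\bar\chi_N+o(1)\big)^{\lfloor h/N\rfloor}.$$
By Lemma 15 we can fix $\Lambda$ so that the base is at most $1/2$. Then $T_{\rm relax}\ge c\,n\,2^{h/N}$ with $N\le C\Lambda\delta^{-1/2}$. The bound on $T_{\rm mix}$ follows from (1). ∎

### 6.3. Proofs of lemmas

*Proof of Lemma 14.* Fix $j$, and cut off the first and last $j$ edges of the arm. By (13),
$$D\le C\mathrm e^{-cj}+C_j\sum|A_i-A_i^\circ|,$$
where the sum is over the interiors of the two short arms. Also $|\Xi|\le C|\Xi_{\rm mid}|$, where $\Xi_{\rm mid}$ belongs to the middle arm. Approximate independence and (15) give
$$b^k\,\mathrm E[|\Xi|^2D^2]\le C\mathrm e^{-cj}+C_j\,\mathrm E|m-m^\circ|^2 .$$
Let $\delta\to0$ using (14), and then let $j\to\infty$. ∎

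Lemma 14 has the following consequence. Take at most three arms, with lengths in $[N/10,N]$ and total length $k$. Let $G$ be a fixed smooth function of their matrices $\Xi_i$, their end vectors and the fields at the junctions. Suppose $G$ vanishes whenever some $\Xi_i$ does. Let $G^*$ be its Taylor term that is multilinear in the $\Xi_i$, evaluated at the $\bar\Xi_i$ and at the noiseless end vectors and fields. Then
$$b^k\,\mathrm E|\bar G-G^*|^2=o(1). \tag{16}$$
Indeed, replacing $G$ by its multilinear term with noiseless coefficients costs $O\big(\prod_i|\Xi_i|\,(\sum_iD_i+\sum|A-A^\circ|)\big)$. This is negligible by approximate independence, (14), (15) and Lemma 14. The multilinear term averages to $G^*$, because different arms have independent noise.

We also need to know that three arms interact where they meet.

**Lemma 16.** *Let $u_0,\dots,u_3$ have entries in $[c,C]$, and let $\varphi_1,\varphi_2,\varphi_3$ have zero sum. Permute each pair $(u_i,\varphi_i)$, $i=1,2,3$, by an independent uniform permutation. Let $A$ be an independent product of $b-1$ independent vectors $Mm$ with $m\sim W^\circ$. Put*
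$$J=\frac d{dz}\Big|_{z=0}\mathrm{Cov}_{p(z)}(\varphi_1,\varphi_2),\qquad p(z)\propto u_0u_1u_2\,M\big(Au_3\mathrm e^{z\varphi_3}\big).$$
*Then $\mathrm EJ^2\ge c'|\varphi_1|^2|\varphi_2|^2|\varphi_3|^2$ for small $\delta$.*

*Proof.* By homogeneity, compactness and (14), it suffices to prove $\mathrm EJ^2>0$ at $\theta_c$, with $m\sim W_*$ and nonzero $\varphi_i$.

We first show that the support $S$ of $Mm$ is Zariski dense in projective space. It is permutation invariant, has at least two points, and satisfies $M(S\cdots S)\subseteq S$, with $b$ factors. It is infinite, because a finite such set would have $|SS|>|S|$.

So the complex Zariski closure of $S$ has dimension $k\ge1$. Choose $w\in S$ that is a smooth point of a $k$-dimensional component. Let $T\subseteq\mathbb C^q/\mathbb C\mathbf1$ be the tangent space there, in logarithmic coordinates. The permutations act irreducibly on this quotient, so if $k<q-1$ there is a permutation $\pi$ with $\pi T\ne T$. Near $(w,\pi w)$, the map $(w_1,w_2)\mapsto M(w_1w_2w^{b-2})$ sends pairs from the closure into the closure. Its rank there is $\dim(T+\pi T)>k$, a contradiction.

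Thus the support of $A$ is Zariski dense. Choose the first two permutations so that both $\varphi_1$ and $\varphi_2$ differ in coordinates $1$ and $2$. The rational function
$$R(w)=\mathrm{Cov}_{p}(\varphi_1,\varphi_2),\qquad p\propto u_0u_1u_2w,$$
vanishes at $\mathbf e_1$ but not at $\mathbf e_1+\mathbf e_2$. Hence $w\mapsto R(Mw)$ is not constant.

If $\mathrm EJ^2=0$, then for every $\pi$ the derivative of this function in the logarithmic direction $\pi\varphi_3$ vanishes on a Zariski dense set, and so vanishes identically. These directions span the zero-sum vectors, and the function is invariant under scaling. So it is constant, a contradiction. ∎

*Proof of Lemma 15.* Suppose $\bar\chi_N>\varepsilon$. By (13), (16) and approximate independence, $\bar\chi_N\le C\bar\chi_k\bar\chi_{N-k}+o(1)$. With (15), this gives
$$\bar\chi_k\ge c\varepsilon\qquad(N/10\le k\le9N/10). \tag{17}$$

Fix an arm $v_0,\dots,v_N$. For an edge $e$ in one of its hanging subtrees, let $\nabla_e\Xi$ be the change in $\Xi$ when $e$ is switched from closed to open. The edges are independent, so Bessel's inequality gives
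$$\chi_N\ge\eta(1-\eta)\,b^N\sum_e\mathrm E\big|\overline{\nabla_e\Xi}\big|^2. \tag{18}$$

Fix $k,l\in[N/10,9N/10]$, and cut the arm at $v_k$ into arms 1 and 2. Let arm 3 be $w_0,\dots,w_l$, where $w_0\ne v_{k+1}$ is a child of $v_k$. Let $e$ join $w_l$ to a child. There are at least $b^l$ such edges, and different pairs $(k,l)$ give different edges.

The difference $\nabla_e\Xi$ vanishes unless the path from $v_k$ to $w_l$ is open, which has probability at least $1/2$. On that event it is a function $G$ of the three arms to which (16) applies.

To compute $G^*$, let $A',A,A''$ be the noiseless fields at $v_k,w_0,w_l$ from the children not yet used. Let $L$ be the noiseless vector sent across $e$. Put
$$\varphi_3=\bar\Xi_3(p_L-p_{\mathbf1}),\qquad p_w\propto\rho_3^\circ A''w .$$
By (13), each entry of $G^*$ is the quantity $J$ of Lemma 16. Here $\varphi_1$ is a row of $\bar\Xi_1$, $\varphi_2$ is a column of $\bar\Xi_2$, and
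$$(u_0,u_1,u_2,u_3)=(A',\rho_1^\circ,\lambda_2^\circ,\lambda_3^\circ).$$

At the cost of a constant, we may treat all pieces as independent. For a row $\varphi$ of $\bar\Xi_3$, we have $|\varphi\cdot(p_L-p_{\mathbf1})|\asymp|\mathrm{Cov}_{p_{\mathbf1}}(\varphi,L)|$. Since $\mathrm E|L-\mathbf1|^2\ge c$, the ordering argument of Lemma 4 gives $\mathrm E|\varphi_3|^2\ge c\,\mathrm E|\bar\Xi_3|^2$.

Choose the row $\varphi_1$ and the column $\varphi_2$ uniformly. Then the three pairs $(u_i,\varphi_i)$ are independent and have permutation-invariant laws. Lemma 16 and (17) give
$$b^{N+l}\,\mathrm E|G^*|^2\ge c\,\bar\chi_k\bar\chi_{N-k}\bar\chi_l\ge c\,\varepsilon^3 .$$
Summing over $k$ and $l$ in (18), and using (16), we obtain
$$\chi_N\ge c\,\eta N^2\big(\varepsilon^3-o(1)\big)\ge c\,\Lambda^2\big(\varepsilon^3-o(1)\big).$$
For large $\Lambda$ and small $\delta$, this contradicts (15). ∎

## 7. Conclusions

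Three questions remain open.

The proof of Theorem 2 needs large $q$ and $b$ only for Lemma 11. A proof of that static statement for all $q\ge5$ and $b\ge2$ would give the power law in full generality.

We have not identified the power in Theorem 2. Mode-coupling theory [6] predicts a value that depends on the model.

Our constants degenerate as $\theta\to-1/(q-1)$, so proper colorings themselves are not covered. The root update in Lemma 9 can then be blocked by the children. The connectivity arguments of Sly and Zhang [15] may provide a substitute.
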